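\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\Gb}{\overline{\Gamma}}

\title[Reciprocity obstructions and the metaplectic kernel]{On reciprocity obstructions for thin orbits and the metaplectic kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integers represented by an orbit of a thin group can avoid all squares, or all fourth powers, although no congruence excludes them. We classify the obstructions of this kind for linear forms on orbits of groups containing transvections, in every rank and over every number field. Along the values of any polynomial, and outside a set of arguments of density zero, the only obstructions are congruences and, in rank two, the metaplectic kernel. Obstructions of every prime power order occur. No assumption is made on the critical exponent.
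\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a number field with ring of integers $\OO$, and let $n$ be the order of its group $\mu$ of roots of unity. Let $\Gamma$ be a subgroup of $\SL_r(\OO)$ with $r\geq2$. A non-zero row $\ell$ and a non-zero column $w$ over $\OO$ define a function
\[
f(\gamma)=\ell\gamma w.
\]
An integer $t\in\OO$ is \emph{represented} if $t\in f(\Gamma)$, and \emph{admissible} if it is represented modulo every non-zero ideal. The local-global problem for thin orbits asks which admissible integers are represented when $\Gamma$ has infinite index in the integral points of its Zariski closure. (See \cite{Ko} for a survey.)

Reciprocity laws can remove a whole sequence of admissible integers, such as the squares. Our aim is to find all the polynomial sequences on which anything of this sort happens. We make the following assumption.
\begin{enumerate}
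\item[(T)] Every subgroup of finite index in $\Gamma$ is irreducible on $F^r$, and there is a nilpotent matrix $E$ of rank one such that $1+xE\in\Gamma$ for all $x\in\OO$.
\end{enumerate}
A subgroup of $\SL_2(\Z)$ satisfies (T) exactly when it is non-elementary and has a parabolic element. Other examples are the non-elementary subgroups of Bianchi groups with a cusp of rank two, and the thin hypergeometric groups of \cite{BT}.

For $r=2$, let $\Gb$ be the closure of $\Gamma$ in $\SL_2(\OO)$ for the topology induced by the profinite topology of $\SL_3(\OO)$. We call it the \emph{metaplectic closure}. It is cut out by congruences and by Kubota's power residue symbol. Our main result (Theorem \ref{T:main}) is the following.

\begin{Thm*}
Assume {\rm(T)}, and let $P\in\OO[X]$ be non-constant. For all $m\in\OO$ outside a set of density zero, the following hold.
\begin{enumerate}[(a)]
\item Suppose that $r\geq3$, or that $F$ has a real place, or that $P$ is not a constant times a $k$-th power in $F[X]$ for any divisor $k>1$ of $n$. Then $P(m)$ is represented if and only if it is admissible.
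\item If $r=2$, then $P(m)$ is represented if and only if $P(m)\in f(\Gb)$.
\end{enumerate}
\end{Thm*}

The group $\Gb$ has finite index in $\SL_2(\OO)$, and the non-zero admissible integers that it misses lie in finitely many power classes (Proposition \ref{P:closure}). Conversely, if $F$ is totally imaginary and $k>1$ is a prime power dividing $n$, there is an orbit that misses the $j$-th powers exactly when $k\mid j$ (Theorem \ref{T:examples}). We also treat semigroups of non-negative matrices over $\Z$, where only square classes can be obstructed (Theorem \ref{T:monoid}).

Bourgain and Kontorovich proved by the circle method that almost all admissible integers are represented for thin subgroups of $\SL_2(\Z)$ without parabolic elements (\cite{BK1}), for Zaremba's semigroups (\cite{BK2}) and for Apollonian packings (\cite{BK3}). Zhang (\cite{Z}) treated subgroups of $\SL_2(\Z)$ with parabolic elements. Apart from the Apollonian theorem, these require a critical exponent close to $1$. Haag, Kertzer, Rickards and Stange (\cite{HKRS}) then disproved the Apollonian local-global conjecture by means of quadratic and quartic reciprocity, and Rickards and Stange (\cite{RS}) found quadratic obstructions for semigroups in $\SL_2(\Z)$. These two papers are the closest to ours. They exhibit obstructions, and raise the question of whether there are others. The density theorems just quoted cannot answer it, since their exceptional sets may contain all the values of a polynomial of degree at least two. We know of no published classification.

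Let us be clear about the scope of the theorem. We show that the exceptional $m$ have density zero, with no rate, and we do not show that they are finite in number. Assumption (T) excludes the Apollonian group and the semigroups of continued fractions with bounded partial quotients. It does hold for every subgroup of finite index in $\SL_2(\OO)$. So even for a group without parabolic elements, no overgroup of finite index, congruence or not, yields an obstruction along a polynomial beyond those of the metaplectic closure.

The proof rests on Theorem \ref{T:trilinear}, which concerns the values of $f$ on a product of three unipotent elements. These values fill out residue classes modulo products of two primes. The Chebotarev theorem shows that enough of the classes meet the values of $P$, unless one power residue symbol prevents it, and that symbol turns out to be Kubota's. The idea of covering almost all integers by classes that come from a polynomial identity is taken from work on the Erd\H{o}s--Straus equation (\cite{V}), where reciprocity is known to keep the squares out of such classes (\cite{Sc}). The use of elementary operations to make an entry prime is as in \cite{BMS}.

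Section 2 recalls the power residue symbols and the metaplectic topology. Section 3, the heart of the paper, proves the theorem on three unipotent elements. Sections 4 and 5 apply it in rank two and in higher rank. Section 6 gives the main theorem and the examples.

\quad

\begin{center}{\bf Notations}\end{center}

The letter $S$ denotes the set of archimedean places together with all places above a finite set of rational primes, which includes the divisors of $n$. Its finite part is $S_f$, and $\OO_S$ is the ring of $S$-integers. A vector over $\OO_S$ is \emph{unimodular} if its entries generate $\OO_S$. A positive integer is \emph{deep} if it is an $S$-unit divisible by sufficiently high powers of the primes in $S_f$. The norm of an ideal $\p$ is $N\p$. We put
\[
U(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad L(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
A statement holds for \emph{almost all} $m\in\OO$ if, among the $m$ whose conjugates are bounded by $T$, the proportion of exceptions tends to $0$ as $T\to\infty$.

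\section{\bf The metaplectic topology on $\SL_2$}

\subsection{\bf The local symbols}

Let $(a,b)_v\in\mu$ be the Hilbert symbol of order $n$ on $F_v$. It is bimultiplicative and skew-symmetric, and $(a,-a)_v=(a,1-a)_v=1$. Let $v\notin S$ and let $a$ be a unit at $v$. Then $(a,b)_v=\chi_v(a)^{v(b)}$, where $\chi_v$ is a character of order $n$ of the multiplicative group of the residue field. For $a,b\in F^\times$ we have the product formula $\prod_v(a,b)_v=1$.

For $c,e,t\in F^\times$ we set
\[
\Phi_v(c,e,t)=(c/t,e)_v\,(t,-c)_v,\qquad \Phi_S=\prod_{v\in S}\Phi_v.
\]
Note that $\Phi_v(c,e,t)=1$ if $t/c\in F_v^{\times n}$.

\subsection{\bf The global symbol}

If $c\in\OO_S$ is non-zero and $d\in F$ is a unit at the primes of $\OO_S$ dividing $c$, we define
\[
[c,d]=\prod_{v\notin S,\ v\mid c}(d,c)_v.
\]
The next identity expresses the splitting of Kubota's cocycle (\cite{Ku}). We prove it in order to fix the conventions.

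\begin{Lem}\label{L:Kubota}
Let $(c,d)$ be unimodular, let $g\in\SL_2(\OO_S)$ have left column $\binom be$, and put $(t,s)=(c,d)g$. If $cet\neq0$, then
\[
[t,s]=[c,d]\,[e,b]^{-1}\,\Phi_S(c,e,t).
\]
\end{Lem}
\begin{proof}
We have $t=cb+de$. From $(c,d)=(t,s)g^{-1}$ we get $c\equiv-se$ and $d\equiv sb$ modulo $t$. Let $v\notin S$. If $v$ divides two of $c,e,t$, it divides the third. If it divides none, then $\Phi_v=1$. If it divides exactly one, then
\[
\Phi_v=\begin{cases}
(t/e,c)_v=(d,c)_v&\text{if $v\mid c$},\\
(c/t,e)_v=(b,e)_v^{-1}&\text{if $v\mid e$},\\
(t,-c/e)_v=(s,t)_v^{-1}&\text{if $v\mid t$}.
\end{cases}
\]
If it divides all three, then $b,d,s$ are units at $v$, and
\[
1=(cb/t,de/t)_v=\Phi_v\,(b,e)_v\,(c,d)_v\,(t,b/d)_v.
\]
Hence $\Phi_v=(d,c)_v(b,e)_v^{-1}(s,t)_v^{-1}$ in this case. Therefore $\prod_{v\notin S}\Phi_v=[c,d][e,b]^{-1}[t,s]^{-1}$, and the product formula gives the lemma.
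\end{proof}

\subsection{\bf The topology}

For a multiple $N$ of $n^3$, let $K(N)\subseteq\SL_2(\OO)$ be the principal congruence subgroup of level $N$. An integer congruent to $1$ modulo $N$ is an $n$-th power at every place dividing $N$. If $F$ is totally imaginary and $h=(h_{ij})\in K(N)$, put
\[
\kappa(h)=\prod_{v\mid h_{11}}(h_{21},h_{11})_v,
\]
which is $1$ if $h_{11}$ is a unit. This is Kubota's homomorphism $K(N)\to\mu$, and we let $\Delta(N)$ be its kernel. If $F$ has a real place, we let $\Delta(N)=K(N)$.

By the theorem of Bass, Milnor and Serre (\cite{BMS}), the groups $\Delta(N)$ form a basis of neighborhoods of $1$ for the topology induced on $\SL_2(\OO)$ by the profinite topology of $\SL_3(\OO)$. Since $\SL_2(F)$ commensurates $\SL_3(\OO)$, they define a group topology on $\SL_2(F)$. We call it the \emph{metaplectic topology}.

\begin{Lem}\label{L:invariance}
Let $(c,d)$ be unimodular with $c\neq0$, let $h\in\SL_2(\OO_S)$, and put $(t,s)=(c,d)h$. Assume that $t/c\in F_v^{\times n}$ for all $v\in S$.
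\begin{enumerate}[(a)]
\item If $h$ is unipotent, then $[t,s]=[c,d]$.
\item If $F$ is totally imaginary and $h\in K(N)$, where $N$ is divisible by $n^3$ and by the primes in $S_f$, then $[t,s]=[c,d]\kappa(h)^{-1}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose $h_{21}\neq0$. Lemma \ref{L:Kubota} gives $[t,s]=[c,d][h_{21},h_{11}]^{-1}$. In (a) we have $h_{11}\equiv1$ modulo every prime dividing $h_{21}$, so the last symbol is $1$. In (b) the entry $h_{11}$ is an $n$-th power at all $v\in S$, so the last symbol is $\kappa(h)$ by the product formula.

Suppose $h_{21}=0$. Then $h_{11}$ is an $S$-unit, and $[t,s]=[c,d][c,h_{11}]^{-1}$. In both cases $h_{11}$ is an $n$-th power at all $v\in S$, so $[c,h_{11}]=1$ by the product formula.
\end{proof}

\section{\bf Products of three unipotent elements}

In this section $P\in F[X]$ is non-constant with leading coefficient $u$. Let $k$ be the greatest common divisor of $n$ and the multiplicities of the roots of $P$, so that
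\[
P=uQ^k,\qquad Q\in F[X].
\]
We assume that $P\in\OO_S[X]$ and $u\in\OO_S^\times$, and we fix a positive integer $M\in\OO_S^\times$.

\subsection{\bf The statement}

A \emph{quadruple} $D=(c,d;b,e)$ consists of two unimodular pairs $(c,d)$ and $(b,e)$ with $ce\neq0$. We attach to it a root of unity and a residue class:
\begin{align*}
\sigma(D)&=\big([c,d]\,[e,b]^{-1}\,\Phi_S(c,e,u)\big)^{n/k},\\
B(D)&=\{t\in\OO_S: |t-cb-de|_v\leq|Mce|_v\text{ for all }v\in S_f\}.
\end{align*}
Neither changes if we add $xc$ to $d$, or $xe$ to $b$, with $x\in M\OO$. If $k=1$, then $\sigma(D)=1$.

\begin{Thm}\label{T:trilinear}
Let $D$ be a quadruple with $bd\neq0$ and $\sigma(D)=1$. For almost all $m\in\OO$, if $P(m)\in B(D)$, then
\begin{equation}\label{E:trilinear}
P(m)=(c,d)\,L(y)\,U(x)\,L(y')\binom be
\end{equation}
for some $x,y,y'\in M\OO$. If $F=\Q$ and $b,c,d,e,u>0$, then for almost all such $m>0$ one can take $x,y,y'\geq0$.
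\end{Thm}

\subsection{\bf Two lemmas}

\begin{Lem}\label{L:ray}
Let $(c,d)$ be unimodular with $cd\neq0$, and let $N$ be deep. Let $\mathfrak a$ be an ideal prime to $S$ and to $d$, and fix an invertible class modulo $\mathfrak a$. Let $p$ run through the elements of $c+dN\OO$ that lie in this class and have the sign of $c$ at every real place. Then the prime-to-$S$ part of $p\OO$ runs through all the integral ideals in one ray class. The modulus involves only $S$ and the primes dividing $d\mathfrak a$.
\end{Lem}
\begin{proof}
One such element $p_0$ exists by the Chinese remainder theorem. It is a unit at the primes outside $S$ that divide $d\mathfrak a$, and $|p_0|_v=|c|_v$ for $v\in S_f$. Let $\mathfrak f$ contain the real places, and have exponent $v(dN/c)$ at $v\in S_f$ and $v(d\mathfrak a)$ at $v\notin S$. The elements in question are exactly the $p\in\OO_S$ with $p/p_0\equiv1\ (\mathrm{mod}^\times\,\mathfrak f)$.
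\end{proof}

We need two facts on thin subsets of $F$ in the sense of Serre (\cite[\S9.2, \S13.1]{Se}). First, for $\tau$ outside a thin set, $P(X)-\tau$ is separable and has the same Galois group, as a permutation group, as $P(X)-T$ over $F(T)$. Second, a thin set contains $O(R^{[F:\Q]/2}\log R)$ elements of a given fractional ideal with all conjugates bounded by $R$. This bound is due to S. D. Cohen.

\begin{Lem}\label{L:abelian}
One can write $P=uQ_0^{k_0}+a_0$, with $k_0\mid n$, $Q_0\in F[X]$ and $a_0\in F$, so that the following holds for $\tau$ outside a thin set. If $P(\theta)=\tau$, the largest abelian extension of $F$ in $F(\theta)$ has degree $k_0$ and is generated by a $k_0$-th root of $(\tau-a_0)/u$.
\end{Lem}
\begin{proof}
Put $T=P(X)$. Let $A$ be the largest abelian extension of $F(T)$ in $F(X)$, and let $k_0$ be its degree. By the polynomial form of L\"uroth's theorem, $A=F(Q_0)$ for a monic polynomial $Q_0$, and $T$ is a polynomial in $Q_0$ of degree $k_0$. The Galois group fixes the unique pole of $T$, so it acts on $Q_0$ by affine substitutions over $F$. A finite group of such substitutions has a fixed point. After adding a constant to $Q_0$, the group therefore acts through the roots of unity of order dividing $k_0$. Hence $k_0\mid n$ and $P=uQ_0^{k_0}+a_0$.

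The degree of the largest abelian subfield depends only on the permutation group, so it is still $k_0$ for $F(\theta)$ when $\tau$ avoids a thin set. Since $P-\tau$ is then irreducible, so is $uY^{k_0}+a_0-\tau$. Thus $F(Q_0(\theta))$ is an abelian subfield of degree $k_0$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:trilinear}}

With $p=c+yd$ and $q=e+y'b$, equation \eqref{E:trilinear} reads
\begin{equation}\label{E:pq}
P(m)=bp+dq+xpq.
\end{equation}
We take $y,y'\in N\OO$ for a deep multiple $N$ of $M$, and we require $p/c$ and $q/e$ to be positive at the real places. Then $p/c$ and $q/e$ are $n$-th powers at all $v\in S$ and units at all $v\in S_f$. Moreover $bp+dq\in B(D)$. Lemma \ref{L:invariance}(a) gives $[p,d]=[c,d]$ and $[q,b]=[e,b]$, so
\begin{equation}\label{E:sigma}
\sigma(p,d;b,q)=\sigma(D)=1.
\end{equation}
Suppose that $p$ and $q$ generate distinct primes $\p$ and $\q$ of $\OO_S$, and that $P(m)\in B(D)$. Then the solution $x$ of \eqref{E:pq} lies in $M\OO$ as soon as
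\begin{equation}\label{E:congruences}
P(m)\equiv dq\pmod\p,\qquad P(m)\equiv bp\pmod\q.
\end{equation}
We will fix $p$ and let $q$ vary.

\quad

\noindent\underline{\bf The choice of $p$}:

Let $k_0$ and $a_0$ be as in Lemma \ref{L:abelian}. If $a_0\neq0$, choose a prime $\mathfrak l\notin S$ at which $a_0,b,d$ are units, and require that $\mathfrak l$ divide $bp-a_0$ exactly once. We achieve this by fixing an invertible class of $p$ modulo $\mathfrak l^2$.

By Lemma \ref{L:ray} and the prime ideal theorem for ray classes, there are $\gg R^{[F:\Q]}/\log R$ possible primes $\p$ of norm at most $R^{[F:\Q]}$. We may multiply $p$ by any unit in a fixed subgroup of finite index, so we may assume that its conjugates are $O(R)$. By Cohen's bound, we can therefore choose $p$ with $N\p$ as large as we like, with $\p\nmid bd$, and with $\tau=bp$ outside the thin set of Lemma \ref{L:abelian}.

Fix such a $p$. Let $F'=F(\theta)$, where $P(\theta)=bp$, and let $A$ be the largest abelian extension of $F$ in $F'$.

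\quad

\noindent\underline{\bf The ray class of $q$}:

Fix $m_0\in\OO$ with $P(m_0)\not\equiv0\pmod\p$, and impose on $q$ the further condition $dq\equiv P(m_0)\pmod\p$. By Lemma \ref{L:ray}, the possible primes $\q$ are all the primes in a ray class $C$. Its modulus involves only $S$, $\p$ and the divisors of $b$. Let $H$ be the ray class field. We claim that the Artin symbol of $C$ is trivial on $F'\cap H=A\cap H$.

If $a_0\neq0$, then $A$ is totally ramified at $\mathfrak l$, whereas $H$ is unramified there. So $A\cap H=F$, and the claim holds.

Suppose $a_0=0$. Then $k_0\mid k$, and $A$ is generated by a $k_0$-th root of $bp/u$. Take a prime $\q\in C$ and a corresponding $q$. Outside $S$, the symbol $\Phi_v(p,q,u)$ equals $[p,u/q]$ at $\p$, equals $[q,p/u]$ at $\q$, and is $1$ elsewhere. By the product formula and \eqref{E:sigma},
\[
1=\sigma(p,d;b,q)=\big([p,dq/u]\,[q,bp/u]^{-1}\big)^{n/k}.
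\]
Now $dq/u\equiv Q(m_0)^k\pmod\p$, so $[p,dq/u]^{n/k}=1$. Hence $[q,bp/u]^{n/k}=1$, which says that $bp/u$ is a $k$-th power modulo $\q$. Thus $\q$ splits completely in $A$, and the claim follows.

\quad

\noindent\underline{\bf The sieve}:

By the claim, the Artin symbol of $C$ extends to an element of $\operatorname{Gal}(F'H/F')$. Apply the Chebotarev theorem to this element. We obtain a set of primes of $F'$ of degree one whose reciprocal norms have divergent sum. The primes $\q$ of $F$ below them lie in $C$, and $\sum1/N\q=\infty$. Since $\theta$ is integral over $\OO_S$, for each such $\q$ there is $m_\q\in\OO$ with $P(m_\q)\equiv bp\pmod\q$.

If $m\equiv m_0\pmod\p$ and $m\equiv m_\q\pmod\q$ for one of these $\q$, then \eqref{E:congruences} holds. Given $\epsilon>0$, choose finitely many of them with $\prod(1-1/N\q)<\epsilon$, and do so for each class $m_0$. The $m$ not covered lie in a union of residue classes of density at most
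\[
\epsilon+\frac{\deg P}{N\p}.
\]
This can be made arbitrarily small, which proves the first assertion.

In the positive case over $\Q$, we use only $p>c$ and $q>e$, so that $y,y'>0$. For each of the finitely many pairs $(p,q)$ in use, \eqref{E:pq} gives $x>0$ when $m$ is large. This proves the second assertion. \qed

\section{\bf Orbits in rank two}

\subsection{\bf The setting}

We treat two cases together.

In the \emph{group case}, $\Gamma\subseteq\SL_2(\OO)$ satisfies (T). It contains conjugates of $1+\OO E$ that fix two different lines. After conjugating by an element of $\SL_2(F)$, and changing $\ell$ and $w$ accordingly, we may assume that $\Gamma$ contains $U(M\OO)$ and $L(M\OO)$ for some positive integer $M$. We write $\Lambda$ for the corresponding conjugate of $\SL_2(\OO)$.

In the \emph{positive case}, $F=\Q$ and $\Gamma$ is a monoid of non-negative matrices in $\SL_2(\Z)$ containing $U(M)$ and $L(M)$. The vectors $\ell$ and $w$ are primitive and non-negative, $u>0$, and $m$ runs through the positive integers.

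Let $P\in\OO[X]$, with $u$ and $k$ as in Section 3. Choose $S$ so that $u$ and $M$ are $S$-units, $\ell$ and $w$ are unimodular, and, in the group case, $\Lambda\subseteq\SL_2(\OO_S)$. Choose $\beta\in\SL_2(\OO_S)$ with left column $w$; in the positive case take $\beta\in\SL_2(\Z)$. For $g\in\SL_2(\OO_S)$ we have $\ell g\beta=(f(g),s)$ for some $s$. If $f(g)\neq0$, we put
\[
\varepsilon(g)=[f(g),s].
\]

\subsection{\bf Good elements}

If $k=1$, or if we are in the group case and $F$ has a real place, we call every $\gamma\in\Gamma$ \emph{good}. Otherwise we call $\gamma$ good if
\begin{equation}\label{E:good}
f(\gamma)\in uF_v^{\times k}\ \text{ for all } v\in S,\qquad \varepsilon(\gamma)^{n/k}=1.
\end{equation}

\begin{Prop}\label{P:rank2}
There is a non-zero ideal $\rr$, supported on $S$, with the following property. If $\gamma$ is good, then for almost all $m$ the congruence $P(m)\equiv f(\gamma)\pmod\rr$ implies that $P(m)$ is represented.
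\end{Prop}
\begin{proof}
To $\gamma_1,\gamma_2\in\Gamma$ we attach $D=(c,d;b,e)$, where $(c,d)=\ell\gamma_1$ and $\binom be=\gamma_2w$. The right side of \eqref{E:trilinear} is then represented, provided that $x,y,y'\geq0$ in the positive case.

Fix a finite set $Y$ of more than $|S|$ positive multiples of $M$, such that the second entry of $L(y)w$ is non-zero for all $y\in Y$. For $v\in S_f$, the rows $\ell\gamma$ stay in a compact subset of $F_v^2\setminus\{0\}$. So there is $\delta>0$ such that, for each $\gamma$ and $v$, the first entry of $\ell\gamma L(-y)$ has $v$-adic size less than $\delta$ for at most one $y\in Y$. Choose a $y$ that is excluded by no $v$, and put
\[
\gamma_1=\gamma L(-y),\qquad\gamma_2=L(y).
\]
Then $|ce|_v$ is bounded below independently of $\gamma$, and $cb+de=f(\gamma)$. Hence there is a fixed $\rr$ with $f(\gamma)+\rr\subseteq B(D)$.

In the positive case we need $\gamma_1\in\Gamma$. To secure this, first replace $\gamma$ by $\gamma L(N)$, where $N>\max Y$ is a deep multiple of $M$. This preserves the class of $f(\gamma)$ modulo $\rr$. It also preserves \eqref{E:good}, by Lemma \ref{L:invariance}(a) with $h=\beta^{-1}L(N)\beta$.

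We now show that we can have $\sigma(D)=1$. This is clear if $k=1$. If \eqref{E:good} holds, Lemma \ref{L:Kubota} with $g=\gamma_2\beta$ gives $\sigma(D)=\varepsilon(\gamma)^{n/k}=1$.

There remains the group case with a real place $v_0$, where $n=k=2$. Suppose $\sigma(D)=-1$. Replacing $\gamma_1$ by a suitable $\gamma_1U(x)$, we may assume that $deu<0$ at $v_0$. Choose $z\in\OO$, divisible by a deep integer, such that $c'=c+zd$ has the sign of $-c$ at $v_0$ and the sign of $c$ at the other real places. At $v_0$ the sign of $c'$ is that of $zd$. With signs taken at $v_0$, Lemma \ref{L:Kubota} gives
\[
\frac{[c',d]}{[c,d]}=\Phi_{v_0}(c,z,c')=\operatorname{sgn}(zc')=\operatorname{sgn}(d),
\qquad
\frac{\Phi_S(c',e,u)}{\Phi_S(c,e,u)}=\operatorname{sgn}(eu).
\]
So replacing $\gamma_1$ by $\gamma_1L(z)$ reverses $\sigma(D)$, and it leaves $B(D)$ unchanged.

Finally, if $d=0$ replace $\gamma_1$ by $\gamma_1U(M)$, and if $b=0$ replace $\gamma_2$ by $U(M)\gamma_2$. Theorem \ref{T:trilinear} now applies.
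\end{proof}

\section{\bf Orbits in higher rank}

Let $r\geq3$, assume (T), and let $P\in\OO[X]$ be non-constant. The extra dimensions allow us to subtract a constant from $P$, and so to reach the case $k=1$.

\subsection{\bf Transvections in general position}

The intersection of $\Gamma$ with the identity component of its Zariski closure acts irreducibly, and it is dense in an irreducible variety. So any finitely many functions $\gamma\mapsto\ell'\gamma^{\pm1}w'$, with $\ell',w'\neq0$, are simultaneously non-zero at some element of $\Gamma$.

By repeated use of this remark we find $\Gamma$-conjugates $z_i\lambda_i$ of $E$, for $1\leq i\leq r$, such that the columns $z_i$ form a basis, the rows $\lambda_i$ form a basis, and $\lambda_iz_j\neq0$ for $i\neq j$. Put $T_i(x)=1+xz_i\lambda_i$. Choose a positive integer $M\in\lambda_1z_2\OO\cap\lambda_2z_1\OO$. Then choose $S$ so that both bases are bases over $\OO_S$, the vectors $\ell$ and $w$ are unimodular, and $u$, $M$ and the $\lambda_iz_j$ with $i\neq j$ are $S$-units.

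\begin{Lem}\label{L:coprime}
Let $\xi$ be a unimodular row, and let $H$ be generated by the $T_i(N\OO)$ with $N$ deep. Given finitely many non-constant affine functions on rows, there is $h\in H$ such that none of them vanishes at $\xi h$ and $(\xi hz_1,\xi hz_2)$ is unimodular. The same holds for columns, with $\lambda_1,\lambda_2$ in place of $z_1,z_2$.
\end{Lem}
\begin{proof}
Use the coordinates $\xi_i=\xi z_i$. Then $T_j(x)$ adds $x\xi_j\lambda_jz_i$ to $\xi_i$. Adjoin to the given functions the linear forms
\[
\phi_j=\xi_1\lambda_jz_2-\xi_2\lambda_jz_1,\qquad 3\leq j\leq r.
\]
A non-zero $H$-stable space of rows contains one $\lambda_j$, and hence all of them. So the differences $\xi h-\xi$ span the space of rows, and none of our functions vanishes on all of $\xi H$. Since $H$ has connected Zariski closure, we may assume that none vanishes at $\xi$.

Suppose that $(\xi_1,\dots,\xi_j)$ is unimodular for some $j\geq3$, as is the case for $j=r$. The operation $T_j(x)$ fixes $\xi_j$ and $\phi_j$. A prime dividing the new $\xi_1,\dots,\xi_{j-1}$ must therefore divide $\phi_j$ and not $\xi_j$. At each of these finitely many primes, the new $\xi_1$ is a unit for all but one residue of $x$. So infinitely many $x\in N\OO$ make $(\xi_1,\dots,\xi_{j-1})$ unimodular, and each of our functions vanishes for at most one $x$. Descending induction on $j$ finishes the proof. The case of columns is the transpose.
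\end{proof}

\subsection{\bf Reduction to a plane}

\begin{Prop}\label{P:higher}
There is a non-zero ideal $\rr$ such that, for each $\gamma\in\Gamma$ and almost all $m$, the congruence $P(m)\equiv f(\gamma)\pmod\rr$ implies that $P(m)$ is represented.
\end{Prop}
\begin{proof}
We have $\OO_S^r=\OO_Sz_1\oplus\OO_Sz_2\oplus V$, where $V\neq0$ is the common kernel of $\lambda_1$ and $\lambda_2$. For $\gamma_1,\gamma_2\in\Gamma$ write
\[
(c,d)=(\ell\gamma_1z_1,\ell\gamma_1z_2),\qquad\gamma_2w=bz_1+ez_2+w',\qquad a=\ell\gamma_1w',
\]
with $w'\in V$. The transvections $T_1(x)$ and $T_2(x)$ fix $V$, and they act on the plane by $U(x\lambda_1z_2)$ and $L(x\lambda_2z_1)$. So $a$ plus the right side of \eqref{E:trilinear} is represented.

Choose a finite set $Y\subseteq\Gamma$ with more than $(r-1)|S|$ elements, such that any $r$ of the vectors $\eta z_1$ with $\eta\in Y$ are independent, and $\lambda_1\eta^{-1}w\neq0$ for all $\eta\in Y$. By compactness there is $\delta>0$ such that, for each $\gamma$ and $v\in S_f$, at most $r-1$ elements $\eta\in Y$ satisfy $|\ell\gamma\eta z_1|_v<\delta$. Take an $\eta$ that is excluded by no $v$, and put $\gamma_1=\gamma\eta$ and $\gamma_2=\eta^{-1}$. Then $|ce|_v$ is bounded below independently of $\gamma$. Fix $\rr$, supported on $S$, with $\rr\subseteq Mce\OO_v$ for all $\gamma$ and all $v\in S_f$.

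Apply Lemma \ref{L:coprime} to $\ell\gamma_1$, so that $(c,d)$ becomes unimodular, $d\neq0$, and $\ell\gamma_1$ is non-zero on $V$. Now $a$ is a non-zero linear function of $\gamma_2w$. Apply the lemma to $\gamma_2w$, so that $(b,e)$ becomes unimodular, $b\neq0$, and $a$ is not a critical value of $P$. Since $N$ is deep, these changes preserve $|c|_v$ and $|e|_v$ for $v\in S_f$, and the class of $f(\gamma_1\gamma_2)=a+cb+de$ modulo $\rr$.

Thus $P(m)\equiv f(\gamma)\pmod\rr$ implies $P(m)-a\in B(c,d;b,e)$. The polynomial $P-a$ has simple roots, so Theorem \ref{T:trilinear} applies to it with $k=1$.
\end{proof}

\section{\bf The classification of reciprocity obstructions}

\subsection{\bf The main theorem}

\begin{Thm}\label{T:main}
Let $\Gamma\subseteq\SL_r(\OO)$ satisfy {\rm(T)}, and let $P\in\OO[X]$ be non-constant. The following hold for almost all $m\in\OO$.
\begin{enumerate}[(a)]
\item Suppose that $r\geq3$, or that $F$ has a real place, or that $P$ is not a constant times a $k$-th power in $F[X]$ for any divisor $k>1$ of $n$. Then $P(m)$ is represented if and only if it is admissible.
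\item If $r=2$, then $P(m)$ is represented if and only if $P(m)\in f(\Gb)$.
\end{enumerate}
\end{Thm}
\begin{proof}
Necessity is clear in both parts. An admissible integer is congruent modulo $\rr$ to some $f(\gamma)$, and there are finitely many classes modulo $\rr$. So (a) follows from Propositions \ref{P:rank2} and \ref{P:higher}.

The elements of $f(\Gb)$ are admissible, so in (b) we may assume that $F$ is totally imaginary. We use the setting of Section 4, and discard the finitely many roots of $P$. Let $t=P(m)=f(g)$ with $g\in\Gb$. For any $N$ there is $\gamma\in\Gamma$ with $h=\beta^{-1}g^{-1}\gamma\beta\in\Delta(N)$, and then $\ell\gamma\beta=(\ell g\beta)h$. Take $N$ deep in terms of $g$. Then $f(\gamma)\equiv t\pmod\rr$, and $f(\gamma)/t\in F_v^{\times n}$ for all $v\in S$. Lemma \ref{L:invariance}(b) gives $\varepsilon(\gamma)=\varepsilon(g)$.

Since $t=uQ(m)^k$, we have $k\mid v(t)$ for all $v\notin S$, and so $\varepsilon(g)^{n/k}=1$. Hence $\gamma$ is good. We conclude by applying Proposition \ref{P:rank2} to one good element for each class modulo $\rr$ that arises in this way.
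\end{proof}

In the positive case, call $t>0$ \emph{metaplectically admissible} if there is an integer $s$ prime to $t$ with the following property. For every $N$, some row $(t',s')\in\ell\Gamma\beta$ is congruent to $(t,s)$ modulo $N$, and the Kronecker symbols $\left(\frac{s'}{t'}\right)$ and $\left(\frac st\right)$ agree. This is plainly necessary for $t$ to be represented, and the obstructions of \cite{RS} come from this symbol. The next theorem applies, for instance, to the thin monoid generated by $U(1)$ and $L(4)$, which is studied there.

\begin{Thm}\label{T:monoid}
In the positive case, for almost all $m>0$, the integer $P(m)$ is represented if and only if it is metaplectically admissible. If $P$ is not a constant times a square, admissibility suffices.
\end{Thm}
\begin{proof}
If $k=1$, every element is good, and Proposition \ref{P:rank2} applies as before. Let $k=2$, and let $t=P(m)>0$ be metaplectically admissible. Take $(t',s')=\ell\gamma\beta$ as in the definition, with $N$ deep. Then $t'\equiv t\pmod\rr$. As $t'>0$, the ratio $t'/t$ is a square at all $v\in S$. The factors of the two Kronecker symbols at $S_f$ agree, so $\varepsilon(\gamma)=[t,s]$. This is $1$, because $v(t)$ is even for $v\notin S$. So $\gamma$ is good, and we apply Proposition \ref{P:rank2}.
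\end{proof}

\subsection{\bf The integers missed by the metaplectic closure}

\begin{Prop}\label{P:closure}
Let $\Gamma\subseteq\SL_2(\OO)$ satisfy {\rm(T)}. Then $\Gb$ is open of finite index. The non-zero admissible integers outside $f(\Gb)$ lie in finitely many cosets of the groups $F^{\times j}$, with $j\mid n$ and $j>1$. There are none if $F$ has a real place.
\end{Prop}
\begin{proof}
We use the setting of Section 4. The groups $U(M\OO_v)$ and $L(M\OO_v)$ generate an open subgroup of $\SL_2(\OO_v)$, which is the whole group if $v\nmid M$. So the congruence closure of $\Gamma$ has finite index in $\Lambda$. Since $[K(N):\Delta(N)]\leq n$, the metaplectically open subgroups of $\Lambda$ containing $\Gamma$ have bounded index. Their intersection $\Gb$ is therefore one of them. Enlarge $S$ so that $\beta\Delta(N)\beta^{-1}\subseteq\Gb$ for deep $N$.

Let $t\neq0$ be admissible. By compactness, $t=f(g_S)$ for some $g_S$ in the closure of $\Gamma$ in $\prod_{v\in S_f}\SL_2(F_v)$. Fix $\gamma\in\Gamma$ close to $g_S$, and $\alpha\in\SL_2(\OO_S)$ with bottom row $\ell$. Choose $s\in\OO_S$ prime to $t$, and $a\in\OO_S$ with $as\equiv1\pmod t$, so that at $S_f$ they are close to the lower right and upper left entries of $\alpha g_S\beta$ respectively. Then
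\[
g=\alpha^{-1}\begin{pmatrix}a&(as-1)/t\\t&s\end{pmatrix}\beta^{-1}
\]
satisfies $f(g)=t$, and $h=\beta^{-1}\gamma^{-1}g\beta$ lies in $K(N)$ with $N$ deep. If $F$ has a real place, it follows that $g\in\Gb$.

Let $F$ be totally imaginary, and suppose that $n$ and the $v(t)$ with $v\notin S$ have no common factor. The invertible class of $s$ modulo $t\OO_S$ is at our disposal, so we can arrange that $[t,s]=\varepsilon(\gamma)$. Lemma \ref{L:invariance}(b) gives $\kappa(h)=1$, and again $g\in\Gb$. Finally, for each $j$, the $t$ with $j\mid v(t)$ for all $v\notin S$ form finitely many cosets of $F^{\times j}$.
\end{proof}

\subsection{\bf Obstructions of every order}

\begin{Thm}\label{T:examples}
Let $F$ be totally imaginary, let $\zeta\in\mu$, and let $N$ be a multiple of $n^3$. Let $\Gamma$ be any subgroup of $\Delta(n^3)$ whose closure in $\SL_2(\widehat\OO)$ contains $U(N\widehat\OO)$ and $L(N\widehat\OO)$. There are $\ell$ and $w$ with the following properties.
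\begin{enumerate}[(a)]
\item Every $t\equiv1\pmod N$ is admissible.
\item If $\zeta\notin\mu^j$, no $j$-th power is represented.
\item If $\zeta\in\mu^j$ and $\Gamma$ contains $U(N\OO)$ and $L(N\OO)$, then $m^j$ is represented for almost all $m\equiv1\pmod N$.
\end{enumerate}
\end{Thm}
\begin{proof}
Choose a prime element $c\equiv1\pmod N$, and then $d\equiv1\pmod N$ prime to $c$ with $[c,d]=\zeta$. Put $\ell=(c,d)$ and $w=\binom10$. At $v\mid N$, the values $f(L(y))=c+yd$ with $y\in N\OO_v$ fill out $1+N\OO_v$. At the other finite places the closure of $\Gamma$ contains $\SL_2(\OO_v)$. This gives (a).

For (b), let $S_f$ consist of the divisors of $n$. By Lemma \ref{L:invariance}(b), every $(t,s)\in\ell\Gamma$ satisfies $[t,s]=\zeta$. If $t=z^j$, then $\zeta=[z,s]^j\in\mu^j$.

For (c), let $S_f$ consist of the divisors of $N$, and take $M=N$, $\beta=1$ and $P=X^j$. Then $k=\gcd(j,n)$ and $\zeta^{n/k}=1$. By Lemma \ref{L:invariance}(a), every $L(y)$ with $y\in N\OO$ is good. The values $c+yd$ meet every class modulo $\rr$ that meets $1+N\OO$, so Proposition \ref{P:rank2} gives (c).
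\end{proof}

Since $\mu$ is cyclic, for each prime power $k>1$ dividing $n$ there is a $\zeta$ such that $\zeta\notin\mu^j$ exactly when $k\mid j$. If $F$ is imaginary quadratic, the group generated by $U(N\OO)$ and $L(N\OO)$ is thin: by the ping-pong lemma, the point $1\in\mathbb C$ lies in its domain of discontinuity. Over $\Q(\sqrt{-3})$, with $\zeta$ of order $3$, it has an orbit that misses every cube but represents $m^2$ for almost all $m\equiv1\pmod N$. Over $\Q(i)$, with $\zeta=-1$, the same holds with fourth powers in place of cubes.

\end{document}
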